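\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title{Sheaves on $\bP^2$ and the Sklyanin algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The virtual Poincar\'e polynomials of semi-stable sheaves of all ranks on a rational surface define, together with the twist by the canonical bundle, an automorphism of a quantum torus. For $\bP^2$, its fixed algebra is shown to be the three-dimensional Sklyanin algebra with its central cubic set equal to one. The modulus of the elliptic curve is the gauge coupling, and the deformation parameter is the variable of the Poincar\'e polynomial. Conversely, this algebra determines the invariants for every rank and all Chern classes. For the other del Pezzo surfaces the fixed algebra consists of symmetric elliptic difference operators, conjugated by a generating series of generalized Appell functions. As an application, a modular completion of the refined Vafa--Witten partition functions of $\bP^2$ is obtained as a harmonic form on the elliptic curve.
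\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Betti numbers of moduli spaces of sheaves on $\bP^2$ are a basic testing ground for the relation between algebraic geometry and gauge theory. Their generating functions $H_{r,k}(z,\tau)$, for rank $r$ and degree $k$, refine the partition functions of twisted $\mathcal N=4$ Yang--Mills theory \cite{VW}. For $r=1$ one finds the inverse of a theta function \cite{Go}, and for $r=2$ an Appell function \cite{Y1}. These functions live on the elliptic curve $E=\bC^*/q^\bZ$, although $q=e^{2\pi i\tau}$ enters the problem only as a variable recording the second Chern class.

Building on \cite{Jo,Mo,Y2}, Manschot \cite{Ma} expressed $H_{r,k}$ for every $r$ in terms of generalized Appell functions. He asked whether these functions have a geometric meaning on $E$, proposed to extend the analysis to other surfaces, and noted that the origin of the non-holomorphic completions is poorly understood.

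In this paper we show that a single geometric object governs all ranks at once: the noncommutative projective plane attached to $E$. Let $w=e^{2\pi iz}$ and let $U,Z$ satisfy $UZ=w^{2/3}ZU$. Put $x^{(r,k)}=U^{3r}(w^{-r}Z)^{3k}$, and form the ordered product
\[
A=\prod_{-3<\mu\le 0}^{\searrow}\Big(1+\sum_{k/r=\mu}H_{r,k}(z,\tau)\,q^{-k^2/2r}\,x^{(r,k)}\Big).
\]
It counts the torsion free sheaves with Harder--Narasimhan slopes in $(-3,0]$. Tensoring with the canonical bundle acts by $T(x^{(r,k)})=q^{3k-9r/2}x^{(r,k-3r)}$. We study the equation
\begin{equation}\label{eq:main}
XA=A\,T(X)
\end{equation}
for Laurent series $X$ in $U$ whose coefficients are holomorphic in $Z\in\bC^*$. This equation is heavily overdetermined: a solution starting at order $U^{-1}$ must satisfy $9r-3$ conditions at order $U^{3r-1}$, for every $r$. Theorem \ref{thm:plane} shows that there are nevertheless three such solutions $X_0,X_1,X_2$. They generate the algebra of all solutions, and its defining relations are
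\[
\mathsf a\,X_{i+1}X_{i+2}+\mathsf b\,X_{i+2}X_{i+1}+\mathsf c\,X_i^2=0\quad(i\in\bZ/3),\qquad \Omega(X_0,X_1,X_2)=1.
\]
These are the relations of the Sklyanin algebra \cite{ATV}, and $\Omega$ is its central cubic. Conversely, the existence of the three solutions determines all $H_{r,k}$ from $H_{1,0}$ (Corollary \ref{cor:unique}). It therefore determines, by \cite{MM}, the intersection Betti numbers of all moduli spaces of semi-stable sheaves of positive rank on $\bP^2$.

Theorem \ref{thm:dP} and Corollary \ref{cor:dP} give the corresponding results for the other del Pezzo surfaces. There the solutions of \eqref{eq:main} are the series $GDG^{-1}$, where $D$ is a symmetric elliptic difference operator and $G$ is a generating series of generalized Appell functions. The reason is that Mozgovoy's product formula for sheaves on a ruled surface is the residue of an elliptic gamma function, divided by its value at the reflected point.

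The closest earlier results are the following.
\begin{itemize}
\item The commutative counterpart belongs to mirror symmetry. Bousseau \cite{Bo1} showed that the invariants of $\bP^2$ are computed by a scattering diagram, and Arg\"uz \cite{Ar} used its relation with a rational elliptic surface to obtain mock modular log Gromov--Witten series. Following \cite{GHK,Ba}, Mizuno \cite{Mi} recently proved that the mirrors of such surfaces are del Pezzo surfaces with an elliptic curve removed. He deduced mock modularity of the genus zero series in all heights. These results concern numerical invariants and commutative algebras. We treat Poincar\'e polynomials and identify the resulting noncommutative algebra explicitly. Our proofs use neither Gromov--Witten theory nor the quantum mirrors of \cite{Bo2}.
\item Symmetric elliptic difference operators go back to Sklyanin \cite{Sk} and van Diejen \cite{vD}. Rains \cite{Ra} constructed noncommutative rational surfaces from them. Their description by residues follows \cite{GKV,Ra}, and our conditions on $G$ are analogous to those defining Baker--Akhiezer functions in \cite{Ch}. The link with the counting of sheaves appears to be new.
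\item Modular completions of the refined partition functions, and a star product governing them, were proposed in \cite{AMP} and studied further in \cite{Al,CM}. We claim no novelty for the transformation law in Theorem \ref{thm:mod}. The point is that it follows from the uniqueness of the noncommutative plane. This application parallels the commutative argument of \cite{Mi}.
\end{itemize}

Section \ref{sec:sheaves} collects the known formulas for sheaves and places them in a quantum torus. Section \ref{sec:appell} constructs $G$ and determines its residues. Section \ref{sec:dP} treats del Pezzo surfaces with a ruling, and Section \ref{sec:rigid} recovers the invariants from the algebra. Section \ref{sec:plane} proves the results for $\bP^2$, and Section \ref{sec:mod} discusses the completion.

\section{Semi-stable sheaves on rational surfaces and the quantum torus}
\label{sec:sheaves}

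Fractional powers of $q$ and $w$ are defined through $\tau$ and $z$. We assume throughout that \emph{$w$ has infinite order in $E$}. Besides the Dedekind function $\eta$ we use
\[
\theta(Y)=\sum_{a\in\bZ}q^{a^2/2}Y^a,\qquad
s(Z)=(Z-Z^{-1})\prod_{m\ge1}\frac{(1-q^mZ^2)(1-q^mZ^{-2})}{(1-q^m)^2}.
\]
For $\eps=\pm1$ and $b\in\bZ$ one has
\begin{equation}\label{eq:s}
s(1/Z)=-s(Z),\qquad s(\eps q^{b/2}Z)=\eps(-1)^bq^{-b^2/2}Z^{-2b}s(Z),
\end{equation}
and $(1-Z^2)/s(Z)\to-1$ as $Z\to1$.

Let $S$ be $\bP^2$, or the blow-up of a Hirzebruch surface $\Sigma_e$, $e\in\{0,1\}$, in $n\ge0$ distinct points. This includes all del Pezzo surfaces. Let $K$ be the canonical class and $d=K^2$. In the second case let $F$ be the fibre, $C$ the section with $C^2=-e$, and $C_1,\dots,C_n$ the exceptional curves. Then $K=-2C-(2+e)F+\sum C_j$ and $d=8-n$. The polarization $J$ is an ample integral class with $K\cdot J<0$, or the pull-back $C+F$ of the hyperplane class to $\Sigma_1$.

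For $\gamma=(r,c,\mathrm{ch}_2)$ with $r\ge1$, let $\CI(\gamma,w;J)$ be $w^{\chi(\gamma,\gamma)}$ times the virtual Poincar\'e polynomial of the stack of slope semi-stable torsion free sheaves of class $\gamma$. The affine line has Poincar\'e polynomial $w^2$. With $r\Delta(\gamma)=c^2/2r-\mathrm{ch}_2$, the generating functions of \cite{Ma} are
\[
H_{r,c}(z,\tau;J)=\sum_{\mathrm{ch}_2}\CI(\gamma,w;J)\,q^{r\Delta(\gamma)-r\chi(S)/24}.
\]
They depend only on $c$ modulo $r$. The same definition applies with $F$ in place of $J$.

\subsection{The quantum torus}
Let $\CO\subset\CM$ be the holomorphic and the meromorphic functions of $Z\in\bC^*$. Let $R=\CO((P))\subset\CM((P))$ be the rings of formal series $\sum_{m\ge m_0}P^m\psi_m(Z)$, with
\[
P\,\psi(Z)=\psi(w^2Z)\,P.
\]
The \emph{leading term} of a series is its term of lowest degree in $P$. Fix a character $c\mapsto t^c$ of $\operatorname{Pic}S$, with $t=1$ for $\bP^2$ and $t^F=1$ otherwise. Put
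\[
x^{(r,c)}=t^c\,P^r\,(w^{-r}Z)^{-K\cdot c},\qquad\text{so that}\qquad
x^{(r,c)}x^{(r',c')}=w^{-K\cdot(rc'-r'c)}\,x^{(r+r',c+c')}.
\]
Let $T$ be the automorphism given by $T(Z)=qZ$ and $T(P)=q^{-d/2}x^{(1,K)}$. For $\bP^2$ we enlarge $R$ to $\CO((U))$, where
\[
U^3=P,\qquad U\psi(Z)=\psi(w^{2/3}Z)\,U,\qquad T(U)=q^{-3/2}w\,UZ^{-3}.
\]

For $\alpha=(r,c)$ let $\mu(\alpha)=J\cdot c/r$, and define
\[
\sm_J(\alpha)=H_{r,c}(z,\tau;J)\,q^{-c^2/2r}x^\alpha,\qquad
A_\mu=1+\sum_{\mu(\alpha)=\mu}\sm_J(\alpha),\qquad
A=\prod^{\searrow}_{K\cdot J<\mu\le0}A_\mu .
\]
The slopes decrease from left to right. Note that $T(\sm_J(r,c))=\sm_J(r,c+rK)$. We will see in Proposition \ref{prop:G} that $A\in R$.

\begin{definition}
For any $A'\in1+P\,\CO[[P]]$, let $\CA(A')$ be the algebra of all $X\in R$ with $XA'=A'\,T(X)$.
\end{definition}

The leading term of such an $X$ is $T$-invariant. The $T$-invariant elements of $P^r\CO$ are the sections of a line bundle of degree $-rd$ on $E$. Hence
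\begin{equation}\label{eq:const}
\CA(A')\cap\CO[[P]]=\bC\qquad\text{if } d>0 .
\end{equation}

\subsection{Three formulas for the invariants}
The first is Mozgovoy's theorem \cite[Theorem 1.1]{Mo}, in the form used in \cite[Section 4]{Ma}. On $\Sigma_e$ the series $H_{r,c}(z,\tau;F)$ vanishes unless $r$ divides $c\cdot F$, and then it equals
\begin{equation}\label{eq:Hr}
H_r=\frac{1}{\eta^{4r}\,s(w)^2s(w^2)^2\cdots s(w^{r-1})^2\,s(w^r)} .
\end{equation}

The second is the blow-up formula \cite{Y2}, \cite[Section 7]{Mo}. It is local at the centre of the blow-up and applies to polarizations which are pulled back, including $F$. If $C'$ is the exceptional curve, it says that $\sum_a\sm_J(r,c+aC')$ is obtained from the element $\sm_J(r,c)$ of the original surface by the substitution
\begin{equation}\label{eq:blowup}
P\ \longmapsto\ \eta^{-1}\sum_{a\in\bZ}q^{a^2/2}x^{(1,aC')}=P\,\theta(t^{C'}Z/w)/\eta .
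\end{equation}
Expanding the $r$-th power gives the usual theta function of $\bZ^r$.

The third is the change of polarization from $F$ to $J$. For a sequence of classes $\alpha_i=(r_i,c_i)$, $1\le i\le\ell$, put $b_i=F\cdot c_i/r_i$ and $\alpha_{\le i}=\alpha_1+\dots+\alpha_i$. Only integral $b_i$ will contribute. Let
\begin{equation}\label{eq:u}
u_i=w^{-2r_i-2r_{i+1}}q^{b_{i+1}-b_i}\quad(i<\ell),\qquad u_\ell=w^{-2r_\ell}q^{-b_\ell}Z^2 .
\end{equation}
By \eqref{eq:Hr} and \eqref{eq:blowup}, $\sm_F(r_i,c_i+F)=\sm_F(r_i,c_i)\,w^{-2r_i}q^{-b_i}Z^2$. So adding $F$ to $\alpha_{\le i}$, with the other partial sums fixed, multiplies $\sm_F(\alpha_1)\cdots\sm_F(\alpha_\ell)$ on the right by $u_i$. Square brackets around a condition stand for $1$ if it holds and $0$ otherwise.

\begin{proposition}\label{prop:wc}
As series in $q$ with coefficients in $\bC((w^{-1}))$,
\[
\sm_J(\alpha)=\sum_{\alpha_1+\dots+\alpha_\ell=\alpha}\ \prod_{i=1}^{\ell-1}\Big([b_i>b_{i+1}]-[\mu(\alpha_{\le i})>\mu(\alpha)]\Big)\ \sm_F(\alpha_1)\cdots\sm_F(\alpha_\ell).
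\]
\end{proposition}

\begin{proof}
This is Joyce's formula \cite[Definition 4.2, Theorem 6.21]{Jo} with initial polarization $F$, as used for $\Sigma_1$ in \cite[Section 4]{Ma}. We recall why it holds here. Let $J_v=F+vJ$ for $0\le v<\infty$, and $J_\infty=J$. Since $K\cdot J_v<0$, there is no $\mathrm{Ext}^2$ between $J_v$-semi-stable sheaves of equal slope. Harder--Narasimhan filtrations therefore give the formula for the passage from $J_v$ to an infinitesimally close polarization and back \cite[Section 7]{Mo}. Joyce's coefficients are compatible with composition \cite[Theorem 4.5]{Jo}, so it remains to control the walls.

If $\gamma$ splits at $J_v$ into classes $\gamma_i$, then
\[
r\Delta(\gamma)=\sum r_i\Delta(\gamma_i)-\tfrac12\sum r_i\delta_i^2,\qquad \delta_i=c_i/r_i-c/r\in J_v^\perp .
\]
By the Bogomolov inequality and the Hodge index theorem, $r_i\Delta(\gamma_i)\le r\Delta(\gamma)$ and $-\delta_i^2$ is bounded. For $v>0$ we have $(\delta_i\cdot F)(\delta_i\cdot J)\le0$, and $\delta_i\cdot F=0$ only if $\delta_i\cdot J=0$. A bound on $-\delta_i^2$ leaves finitely many such vectors with bounded denominator. There are thus finitely many walls with $v>0$, each contributing a finite sum. At $v=0$ the $\delta_i$ are bounded modulo $F$ and the $b_i$ are equal. By \eqref{eq:u}, the infinite sums at this last wall are geometric series in $w^{-1}$.
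\end{proof}

\section{Generalized Appell functions and their residues}
\label{sec:appell}

In this section and the next, $S\ne\bP^2$. For $\mu\in\mathbb R$, call a sequence $(\alpha_1,\dots,\alpha_\ell)$ \emph{$\mu$-minimal} if
\[
0<J\cdot(c_1+\dots+c_i)-\mu\,(r_1+\dots+r_i)\le J\cdot F\qquad(1\le i\le\ell).
\]
Every sequence arises from a unique minimal one by adding $k_iF$ to $\alpha_{\le i}$ for each $i$. Moreover $\mu(\alpha_{\le i})>\mu$ if and only if $k_i\ge0$. We define
\begin{equation}\label{eq:G}
G_\mu=\sum_{\ell\ge0}(-1)^\ell\sum_{\mu\text{-minimal}}\sm_F(\alpha_1)\cdots\sm_F(\alpha_\ell)\prod_{i=1}^{\ell}\frac1{1-u_i},\qquad G=G_0 .
\end{equation}
For fixed ranks these are generalized Appell functions of the kind introduced in \cite[Section 5.2]{Ma}. They differ from those in the closed formula for $H_{r,c}$ by the last denominator, which depends on $Z$.

To describe the poles, let $\Lambda\subset\bC^*$ be the group of points
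\[
Z_j=\eps\,q^{b/2}w^j,\qquad \eps=\pm1,\quad b,j\in\bZ .
\]
These points are distinct. Each computation below takes place at fixed $(\eps,b)$, which we suppress from the notation. We regard $\Psi=\sum P^m\psi_m\in\CM((P))$ also as a function of $Z$ with values in $\bC((P))$. Right multiplication then reads
\begin{equation}\label{eq:right}
(\Psi\cdot P^k\psi)(Z)=P^k\,\psi(Z)\,\Psi(w^{-2k}Z).
\end{equation}
Write $\Res_j\Psi$ for the value of $(1-Z^2/Z_j^2)\,\Psi(Z)$ at $Z_j$, and put
\[
\beta(Z)=\prod_{j=1}^n\theta(t^{C_j}Z/w)/\eta,\qquad M=q^{b^2}(\eps^et^C)^b .
\]

\begin{definition}
Let $\CW\subset\CM((P))$ consist of the series which have at most simple poles at the points $Z_r$ with $r\ge1$, have no other poles, and satisfy
\begin{equation}\label{eq:res}
\Res_r\Psi=-H_r\,(MP)^r\,\beta(Z_r)\beta(Z_{r-2})\cdots\beta(Z_{2-r})\,\Psi(Z_{-r})
\end{equation}
for all $\eps$, $b$ and $r\ge1$.
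\end{definition}

\begin{proposition}\label{prop:G}
The series \eqref{eq:G} converges in each rank. The $H_{r,c}(z,\tau;J)$ extend meromorphically in $z$, with poles only at torsion points, and $A\in R$. Moreover
\[
G=A\,T(G),\qquad \CW=R\,G .
\]
\end{proposition}

\begin{proof}
Work in ranks at most $N$. In a minimal sequence the numbers $J\cdot c_i$ are bounded. By the Hodge index theorem, $\prod q^{-c_i^2/2r_i}$ decays like a Gaussian. The $H_{r_i,c_i}(z,\tau;F)$ take finitely many values, and the other factors grow at most exponentially. This proves convergence. The same estimate shows that $A\in R$ once the $H_{r,c}(z,\tau;J)$ are defined.

Suppose for the moment that $1<|w|^2<|q|^{-1/N}$ and $|w^{2N}q|<|Z|^2<|w|^2$, and put $b_{\ell+1}=0$. Then $|u_i|<1$ if $b_i\le b_{i+1}$, and $|u_i|>1$ otherwise. In both cases
\[
\sum_{k\in\bZ}\big([b_i>b_{i+1}]-[k\ge0]\big)u_i^k=-\frac1{1-u_i}.
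\]
Applied to Proposition \ref{prop:wc}, this gives a Gaussian sum for $\sm_J(\alpha)$, and hence its continuation in $z$. Applied to \eqref{eq:G}, it gives the absolutely convergent expansion
\[
G_\mu=\sum_{\ell\ge0}\ \sum_{\alpha_1,\dots,\alpha_\ell}e_1\cdots e_\ell\ \sm_F(\alpha_1)\cdots\sm_F(\alpha_\ell),\qquad e_i=[b_i>b_{i+1}]-[\mu(\alpha_{\le i})>\mu].
\]
For $\mu'$ slightly smaller than $\mu$, the factors are $e_i'=e_i-[\mu(\alpha_{\le i})=\mu]$. Thus
\[
e_1\cdots e_\ell-e'_1\cdots e'_\ell=\sum_{j=1}^\ell e_1\cdots e_{j-1}\,[\mu(\alpha_{\le j})=\mu]\,e'_{j+1}\cdots e'_\ell .
\]
In the $j$-th term the first $j$ classes sum to $A_\mu-1$, by Proposition \ref{prop:wc}. The remaining classes sum to $G_{\mu'}$, since removing a class of slope $\mu$ does not change $e_i'$. Hence $G_\mu=A_\mu G_{\mu'}$, and so $G_0=A\,G_{K\cdot J}$. Adding $r_iK$ to each $c_i$ lowers each $b_i$ by $2$, so \eqref{eq:G} gives $G_{K\cdot J}=T(G_0)$. The identity $G=A\,T(G)$ extends to all $z$ and $Z$ by analytic continuation.

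Next we show that $G\in\CW$. The pole at $Z_r$ comes from the terms with $r_\ell=r$ and $b_\ell=b$. There $u_\ell=1$, so the value of $\sm_F(\alpha_\ell)$ depends only on $c_\ell$ modulo $F$. For given $\alpha_1,\dots,\alpha_{\ell-1}$, each class modulo $F$ occurs exactly once. We may take the representatives $rbC+\sum a_jC_j$. By \eqref{eq:Hr} and \eqref{eq:blowup}, the sum of $\sm_F$ over them is
\[
H_r\,(P\beta)^r\,q^{erb^2/2}\,t^{rbC}(w^{-r}Z)^{(2-e)rb}.
\]
Its value at $Z_r$ is $H_r(MP)^r\beta(Z_r)\cdots\beta(Z_{2-r})$. By \eqref{eq:right}, the first $\ell-1$ factors are evaluated at $Z_{-r}$. At that point the last denominator of the shorter sequence equals $1-u_{\ell-1}$. These factors therefore sum to $-G(Z_{-r})$, which proves \eqref{eq:res}.

Finally, \eqref{eq:res} relates $\psi_{m+r}$ at $Z_r$ to $\psi_m$ at $Z_{-r}$. Left multiplication by $\psi\in\CO$ multiplies both by $\psi(Z_{-r-2m})$. So $\CW$ is a left $R$-module. The leading term of an element of $\CW$ is holomorphic by \eqref{eq:res}, and can be removed by subtracting an element of $RG$. Repeating this gives $\CW=RG$.
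\end{proof}

It follows that
\begin{equation}\label{eq:criterion}
T(D)=D\ \text{ and }\ \CW D\subset\CW\qquad\Longrightarrow\qquad GDG^{-1}\in\CA(A).
\end{equation}

\section{Del Pezzo surfaces and elliptic difference operators}
\label{sec:dP}

Assume that $t^{C_j}\notin\Lambda$ for all $j$, so that $\beta$ has no zero on $\Lambda$. Put $\rho=w^2t^C$ and
\[
Q=P\,\varphi(Z),\qquad \varphi(Z)=-\frac{\beta(Z)}{\eta^4\,s(Z/w)\,s(Z/w^2)} .
\]
Like $P$, the element $Q$ is a shift operator: $Q\psi(Z)=\psi(w^2Z)Q$. From \eqref{eq:s} and $\theta(qY)=q^{-1/2}Y^{-1}\theta(Y)$ one finds $T(Q)=\rho^{-2}Q$. At fixed $(\eps,b)$ we write $\nu=(\eps^e\rho)^b$.

\begin{definition}\label{def:D}
Let $\CD$ be the space of finite sums $D=\sum_kQ^kc_k(Z)$, $c_k\in\CM$, with the following properties.
\begin{enumerate}
\item[(a)] $c_{-k}(Z)=c_k(1/Z)$ and $c_k(qZ)=\rho^{2k}c_k(Z)$.
\item[(b)] The $c_k$ have at most simple poles on $\Lambda$. The residues $R_{k,j}$ of $\nu^{-k}c_k\,dZ/Z$ at $Z_j$ satisfy $R_{k,k+l}+R_{l,k+l}=0$ for all $k,l$.
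\item[(c)] Away from $\Lambda$, the function $c_{-k}(Z)/\prod_{i=1}^k\beta(w^{2i}Z)$ is holomorphic for all $k\ge0$.
\end{enumerate}
\end{definition}

These are symmetric elliptic difference operators of the type used in \cite{Ra}, where vanishing conditions such as (c) describe blow-ups. We need no results about them.

\begin{theorem}\label{thm:dP}
One has $G\,\CD\,G^{-1}\subset\CA(A)$. If $d>0$, then
\[
\CA(A)=G\,\CD\,G^{-1},
\]
and every $T$-invariant element of $P^{-N}\CO$ is the leading term of an element of $\CA(A)$.
\end{theorem}

\begin{proof}
Let $D\in\CD$ and $\Psi\in\CW$. By (a), $T(D)=D$. For $k\ge0$ we have $Q^{-k}c_{-k}=P^{-k}\psi_k$ with
\begin{equation}\label{eq:psi}
\psi_k(Z)=(-\eta^4)^k\,c_{-k}(Z)\,\frac{\prod_{i=0}^{2k-1}s(w^iZ)}{\prod_{i=1}^k\beta(w^{2i}Z)} .
\end{equation}
By (a) and (c), $\Psi D$ is therefore holomorphic away from $\Lambda$. To apply \eqref{eq:criterion} it remains to examine the points $Z_j$.

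Define germs $\Gamma$ at these points by $\Gamma=1$ near $Z_0$ and $Z_{-1}$, and by the equation $\Gamma(Z)=P\varphi(Z)\Gamma(Z/w^2)$ of an elliptic gamma function. The function $\varphi$ has simple poles at $Z_1$ and $Z_2$, and is regular and non-zero at the other $Z_j$. So $\Gamma$ is regular and non-zero for $j\le0$, and has a simple pole for $j\ge1$. The quotient $\Gamma(Z)/\Gamma(Z/w^{2r})$ has denominator $\prod_{j=1}^{2r}s(Z/w^j)$. Evaluating it at $Z_r$ with \eqref{eq:s}, and comparing with \eqref{eq:Hr}, gives
\[
\Res_r\Gamma=-H_r\,\big(q^{b^2}w^{-2b}P\big)^r\,\beta(Z_r)\cdots\beta(Z_{2-r})\,\Gamma(Z_{-r}).
\]
Write $\Psi=\Gamma f$. The conditions defining $\CW$ now say exactly that $f$ is regular at all $Z_j$ and that $f(Z_r)=\nu^rf(Z_{-r})$. In terms of the germs $f_j(v)=\nu^{-j/2}f(Z_je^v)$ this reads
\begin{equation}\label{eq:quasi}
f_j(0)=f_{-j}(0).
\end{equation}

By \eqref{eq:right}, passing from $\Psi$ to $\Psi D$ replaces $f_j(v)$ by
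\[
\sum_k\nu^{-k}c_k(Z_je^v)\,f_{j-2k}(v),\qquad\text{where}\quad \nu^{-k}c_k(Z_je^v)=R_{k,j}\,v^{-1}+L_{k,j}+O(v).
\]
The involution $k\mapsto j-k$ changes the sign of $j-2k$, and by (b) also that of $R_{k,j}$. The residue $\sum_kR_{k,j}f_{j-2k}(0)$ thus vanishes by \eqref{eq:quasi}. The value at $v=0$ is
\[
\sum_kL_{k,j}f_{j-2k}(0)+\sum_kR_{k,j}f'_{j-2k}(0).
\]
Condition (a) gives $L_{-k,-j}=L_{k,j}$ and $R_{-k,-j}=-R_{k,j}$. Under $j\mapsto-j$ the first sum is therefore unchanged. The second becomes $-\sum_kR_{k,j}f'_{2k-j}(0)$, and the same involution takes this back to the original sum. So \eqref{eq:quasi} is preserved, and $GDG^{-1}\in\CA(A)$.

Now let $d>0$, and let $P^{-N}\psi_N$ be $T$-invariant with $\psi_N\in\CO$ and $N\ge1$. We construct $D\in\CD$ with this leading term. We choose $c_{-N},c_{-N+1},\dots,c_0$ in this order, define $c_k$ for $k>0$ by (a), and set $c_k=0$ for $|k|>N$. By (a), the equations (b) are unchanged under $b\mapsto b+2$ and under $(k,l)\mapsto(-k,-l)$, and they hold automatically for $l=-k$. It suffices to impose, for each $k\ge0$, the equations pairing $c_{-k}$ with itself or with some $c_l$ with $|l|>k$.

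For $k>0$ these equations prescribe the residues of $c_{-k}$ at the points $Z_j$ with $j>0$ or $j\le-2k$. The simple poles with $-2k<j\le0$ remain free, and they are cancelled exactly by the numerator of \eqref{eq:psi}. So we need a meromorphic section $\psi_k$ of a line bundle of degree $kd>0$ on $E$, with finitely many prescribed principal parts. Such a section exists because $H^1$ vanishes. For $k=N$ the prescribed parts are zero, and we take the given $\psi_N$. For $k=0$ we need an even elliptic function with prescribed simple poles. The prescribed residues are odd under $Z\mapsto1/Z$, so their sum is zero. A solution exists, and we symmetrize it.

Every possible leading term is thus attained in $G\CD G^{-1}$. Subtracting such elements from a given $X\in\CA(A)$ leaves a constant after finitely many steps, by \eqref{eq:const}.
\end{proof}

For the rational elliptic surface one has $d=0$. If $t^K=1$, the construction still works for $N=1$. It gives an operator of van Diejen's type \cite{vD}, with $c_{-1}$ proportional to $\prod_{j=1}^8\theta(t^{C_j}wZ)/\big(s(Z)s(wZ)\big)$, whose conjugate by $G$ lies in $\CA(A)$.

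\section{Recovering the invariants from the algebra}
\label{sec:rigid}

Let $d>0$. Put $(V,\sigma)=(U,w^{2/3})$ for $\bP^2$, and $(V,\sigma)=(P,w^2)$ otherwise. Let $B_m$ be the space of $T$-invariant elements of $V^{-m}\CO$. Then $B=\bigoplus_{m\ge0}B_m$ is the twisted homogeneous coordinate ring \cite{ATV} of $E$, an ample line bundle, and the translation by $\sigma^{-1}$. It is an Ore domain. Its graded ring of fractions is a skew Laurent ring over the function field $\bC(E)$.

Let $A'\in1+P\,\CO[[P]]$. We call $A'$ \emph{unobstructed} if every element of every $B_m$ is the leading term of an element of $\CA(A')$. We call it \emph{normal} if the coefficient of $P^r$ involves only powers $Z^k$ with $-rd<k\le0$. The series $gA'T(g)^{-1}$ with $g\in1+P\,\CO[[P]]$ are called \emph{equivalent} to $A'$.

\begin{proposition}\label{prop:rigid}
Let $A',A''\in1+P\,\CO[[P]]$, with $A'$ unobstructed. If there is a homomorphism $\iota:\CA(A')\to\CA(A'')$ preserving leading terms, then $A'$ and $A''$ are equivalent. Equivalent normal series are equal.
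\end{proposition}

\begin{proof}
Since $\sigma$ has infinite order in $E$, no non-zero element of $V^p\CM$ with $p>0$ commutes with $\bC(E)$. We use this twice.

Suppose that $\iota(X)-X$ always begins at least $p\ge1$ orders in $V$ after $X$. The term at relative order $p$ defines a derivation $\delta$ on $B$, with $\delta(B_m)\subset V^{p-m}\CO$. It extends to the graded ring of fractions, with values in $\CM[V^{\pm1}]$. For $f\in\bC(E)$ write $\delta f=V^p\delta_0f$ and $\tilde f(Z)=f(\sigma^{-p}Z)$. Applying $\delta$ to $f_1f_2=f_2f_1$ gives
\[
(f_2-\tilde f_2)\,\delta_0f_1=(f_1-\tilde f_1)\,\delta_0f_2 .
\]
Hence $\delta=[V^ph,\,\cdot\,]$ on $\bC(E)$, for some $h\in\CM$. Let $\delta'=\delta-[V^ph,\,\cdot\,]$. A non-zero $Y\in B_m$ normalizes $\bC(E)$, so $Y^{-1}\delta'Y$ commutes with $\bC(E)$. Thus $\delta'=0$.

For $Y=V^{-m}\psi\in B_m$ it follows that
\[
h(\sigma^mZ)\,\psi(Z)-h(Z)\,\psi(\sigma^{-p}Z)\in\CO .
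\]
For large $m$ the sections $\psi$ take independent values at any two distinct points of $E$. Solving two of these equations near a given point shows that $h$ is holomorphic there. Conjugating $\iota$ by $(1+V^ph)^{-1}$ now increases $p$.

In the limit, $\iota(X)=gXg^{-1}$ with $g\in1+V\CO[[V]]$. Then $g^{-1}A''T(g)A'^{-1}$ commutes with $\CA(A')$. If it were different from $1$, its first non-trivial term would commute with $B$, and so with $\bC(E)$. Hence $A''=gA'T(g)^{-1}$. This equation determines $g$, because $\CA(A')$ has no non-zero elements of positive order. For $\bP^2$, the series $g$ is therefore invariant under $U\mapsto e^{2\pi i/3}U$, and so is a series in $P$.

Now let $A'$ and $A''$ be normal, and let $P^r\sum_k\psi_kZ^k$ be the leading term of $g-1$. Comparing the coefficients of $P^r$ gives $\psi_{k-rd}=\kappa\, q^k\psi_k$ for $k\le0$ and for $k>rd$, with a constant $\kappa\ne0$. A non-zero coefficient would force growth like $|q|^{-k^2/2rd}$ as $k\to-\infty$ or as $k\to+\infty$. This is impossible for a holomorphic function. So $g=1$.
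\end{proof}

\begin{corollary}\label{cor:dP}
Let $S\ne\bP^2$ be a del Pezzo surface and $J=-K$. Then $A$ is the only normal series $A'$ for which there is a homomorphism $\CD\to\CA(A')$ preserving leading terms. In particular the algebras $\CD$, for varying $t$, determine all $H_{r,c}(z,\tau;-K)$.
\end{corollary}

\begin{proof}
The series $A$ is normal by definition, and unobstructed by Theorem \ref{thm:dP}. The monomials $t^cZ^{-K\cdot c}$ are distinct characters, since $K\cdot F\ne0$.
\end{proof}

\section{The projective plane and the Sklyanin algebra}
\label{sec:plane}

Let $S=\bP^2$, and write $x^{(r,k)}=U^{3r}(w^{-r}Z)^{3k}$ for $r,k\in\frac13\bZ$. The series $A$ is the one in the introduction, and it is normal. A basis of $B_1$ is
\[
\xi_j=\sum_{k\equiv j\ (3)}q^{k^2/6}\,x^{(-1/3,\,k/3)},\qquad j\in\bZ/3 .
\]
Put $\vartheta_j=\sum_{m\equiv j\,(6)}q^{m^2/12}w^{m/3}$. Multiplying out the series shows that
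\begin{equation}\label{eq:skl}
\mathsf a\,\xi_{i+1}\xi_{i+2}+\mathsf b\,\xi_{i+2}\xi_{i+1}+\mathsf c\,\xi_i^2=0,\qquad
(\mathsf a,\mathsf b,\mathsf c)=(\vartheta_2,\vartheta_4,\vartheta_0)\times(\vartheta_5,\vartheta_1,\vartheta_3).
\end{equation}
The \emph{Sklyanin algebra} $\CS$ is the algebra with three generators and the three relations \eqref{eq:skl}. We use one theorem of Artin, Tate and Van den Bergh \cite{ATV}: the map $\CS\to B$ is onto, and its kernel is generated by a central element $\Omega$ of degree three.

\begin{theorem}\label{thm:plane}
There are unique $X_j\in\CA(A)\cap U^{-1}\CO[[P]]$ with leading terms $\xi_j$. They satisfy the relations \eqref{eq:skl}. For a suitable normalization of $\Omega$ they define an isomorphism
\[
\CS/(\Omega-1)\ \cong\ \CA(A).
\]
\end{theorem}

\begin{proof}
Uniqueness follows from \eqref{eq:const}. We construct the $X_j$ on $\Sigma_1$ and then descend.

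\emph{Step 1: comparison with $\Sigma_1$.} For $\lambda\in\bC^*$ put
\[
y=Z/\lambda,\qquad P_\lambda=P\,\eta/\theta(\lambda^2Z/w).
\]
Then $T(P_\lambda)=q^{-4}\lambda^{-6}P_\lambda(y/w)^{-8}$. So $\CO((P_\lambda))$, with coordinate $y$, is the quantum torus of $\Sigma_1$ for $t^C=\lambda^3$, and the two automorphisms $T$ agree. By \eqref{eq:blowup}, the series $A$ of $(\Sigma_1,C+F)$ becomes the series $A$ of $\bP^2$. Proposition \ref{prop:G} provides $G_\lambda$ and $\CW_\lambda$, with $G_\lambda=A\,T(G_\lambda)$. Condition \eqref{eq:res} reads
\[
\Res_r\Psi=-H_r(MP_\lambda)^r\,\Psi(y_{-r}),\qquad y_j=\eps q^{b/2}w^j,\qquad M=q^{b^2}(\eps\lambda^3)^b .
\]

\emph{Step 2: a first order operator.} Let $\lambda'=w^{1/3}\lambda$, so that $M'=w^bM$. From now on $y=Z/\lambda'$. One has
\[
P_\lambda U^{-1}=U^{-1}P_{\lambda'},\qquad (Z/\lambda)\,U^{-1}=U^{-1}\,wy .
\]
Write a given element of $B_1$ as $U^{-1}a(y)$. Then $a(qy)=q^{-3/2}w^{-2}\lambda^{-3}y^{-3}a(y)$. Define
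\[
D=U^{-1}\big(a(y)+P_{\lambda'}\,\hat a(y)\big),\qquad \hat a(y)=\frac{a(1/y)}{\eta^4\,s(y)\,s(y/w)} .
\]
We have $\hat a(qy)=q^{5/2}w^{-3}\lambda'^3y^5\,\hat a(y)$ and $T(U^{-1})=q^{3/2}w\lambda'^3\,U^{-1}y^3$. With the formula for $T(P_{\lambda'})$ this gives $T(D)=D$.

We claim that $\CW_\lambda D\subset U^{-1}\CW_{\lambda'}$. Let $\Psi\in\CW_\lambda$, and write $p$ for the variable $P_\lambda$ or $P_{\lambda'}$. By \eqref{eq:right}, $\Psi D=U^{-1}\Psi'$ with
\[
\Psi'(y)=a(y)\,\Psi(wy)+p\,\hat a(y)\,\Psi(y/w).
\]
This has at most simple poles, at the points $y_j$ with $j\ge0$. Put $y=\eps q^{b/2}y_*$. By \eqref{eq:s} and the quasi-periodicity of $a$,
\[
\eta^4\,s(y_*)\,s(y_*/w)\,\hat a(y)\,\Big|_{y=y_j}=q^{b^2}w^{(4j-2)b}a(1/y_j)=Mw^{jb}\,a(y_{-j}).
\]
We also have $H_1=1/(\eta^4s(w))$ and $H_{r+1}=H_r/\big(\eta^4s(w^r)s(w^{r+1})\big)$. At $y_0$ the two terms of $\Psi'$ then have residues $\mp H_1Mp\,a(y_0)\Psi(y_{-1})$, which cancel. For $r\ge1$ we obtain
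\begin{align*}
\Res_r\Psi'&=-H_{r+1}(Mp)^{r+1}a(y_r)\Psi(y_{-r-1})-H_r(M'p)^r\,a(y_{-r})\Psi(y_{1-r}),\\
\Psi'(y_{-r})&=\frac{H_{r+1}}{H_r}\,Mp\,w^{-rb}\,a(y_r)\Psi(y_{-r-1})+a(y_{-r})\Psi(y_{1-r}).
\end{align*}
The first line is $-H_r(M'p)^r$ times the second, which proves the claim.

\emph{Step 3: descent.} By the claim, $X^\lambda=G_\lambda DG_{\lambda'}^{-1}$ lies in $U^{-1}\CO[[P_{\lambda'}]]$. It satisfies \eqref{eq:main} and has leading term $U^{-1}a$. Rewrite it as $U^{-1}\sum_{m\ge0}P^mf_m(Z)$. The poles of $f_m$ are bounded by a divisor of degree $m$ on $E$, supported on $-q^{1/2}w^\bZ/\lambda'^2$.

Choose two values of $\lambda$ for which these sets are disjoint. Suppose that the two series $X^\lambda$ first differ at index $m\ge1$. The difference of the $f_m$ is a meromorphic section of a line bundle of degree $3-9m$, with at most $2m$ poles. Since $3-7m<0$, it vanishes. So the two series agree, and the $f_m$ have no poles at all. This gives the $X_j$.

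\emph{Step 4: the relations.} Substituting the $X_j$ in \eqref{eq:skl} gives an element of $\CA(A)\cap U^{-2}\CO[[P]]$ without a term in $U^{-2}$. It has positive order, so it is zero. In the same way $\Omega(X_0,X_1,X_2)$ lies in $\CO[[P]]$, so it is a constant $\omega(A)$. We obtain a filtered homomorphism $\CS/(\Omega-\omega(A))\to\CA(A)$. The associated graded ring of the source is a quotient of $\CS/(\Omega)=B$. That of the target is a subring of $B$, and the composite $B\to B$ is the identity. The homomorphism is therefore an isomorphism, and $A$ is unobstructed.

If $\omega(A)=0$, we get a homomorphism from $B=\CA(1)$ to $\CA(A)$ preserving leading terms. Proposition \ref{prop:rigid} then gives $A=1$, which is false. So we may rescale $\Omega$ to make $\omega(A)=1$.
\end{proof}

For $\kappa\in\bC$, let $A^{(\kappa)}$ be obtained from $A$ by the substitution $P\mapsto\kappa P$.

\begin{corollary}\label{cor:unique}
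Let $A'\in1+P\,\CO[[P]]$, and suppose that $\xi_0,\xi_1,\xi_2$ are leading terms of elements of $\CA(A')$. Then $A'$ is equivalent to $A^{(\kappa)}$ for some $\kappa$. In particular, $A$ is the only normal series with this property in which $x^{(1,0)}$ has coefficient $H_{1,0}=1/(\eta^3s(w))$.
\end{corollary}

\begin{proof}
Averaging over $U\mapsto e^{2\pi i/3}U$, we may take the three elements in $U^{-1}\CO[[P]]$. Step 4 then gives $\CA(A')\cong\CS/(\Omega-\kappa)$ with $\kappa=\omega(A')$. Rescaling $U$ shows that $\omega(A^{(\kappa)})=\kappa$. Now apply Proposition \ref{prop:rigid}.
\end{proof}

As an example we work out the first non-trivial condition. Put $\{m\}=w^m-w^{-m}$, and let $\bar H_{2,k}=H_{2,k}-\frac12[2\mid k]\,H_{1,0}^2$ be the rank two coefficient of $\log A_{k/2}$. Conjugate $X_j$ successively by the $A_\mu$, for all real $\mu$. After each period this gives a translate of $X_j$ by a power of $T$. In positive rank, the coefficient of a fixed monomial in these translates tends to zero in both directions. Its jumps therefore add up to zero. For $x^{(5/3,\,m/3)}$ this says
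\[
\sum_{k\in\bZ}\bar H_{2,k}\,\{2m-5k\}\,q^{(2m-5k)^2/20}
=-H_{1,0}^2\sum_{v\equiv m\ (5)}\ \sideset{}{'}\sum_{\substack{u\ge|v|\\ u\equiv v\ (2)}}\{u\}\{v\}\,q^{(5u^2-v^2)/20},
\]
where the prime gives weight $\frac12$ to $u=|v|$. The cases $m=1,2$ determine both $\bar H_{2,0}$ and $\bar H_{2,1}$. For instance
\[
(w-w^{-1})\,H_{2,1}=q^{1/2}\big(1+(w^4+2w^2+3+2w^{-2}+w^{-4})\,q+\dots\big),
\]
in agreement with \cite{Y1}. The identity has the shape of the class number relations of Hirzebruch and Zagier for $\mathbb Q(\sqrt5)$ \cite{HZ}.

\section{The modular completion}
\label{sec:mod}

The series $A$ is a \v Cech cocycle for the covering $\bC^*\to E$, and this covering is not preserved by $\tau\mapsto-1/\tau$. We now replace $A$ by its harmonic Dolbeault representative, which involves no such choice. We keep $S=\bP^2$.

Write $Z=e^{2\pi i\zeta}$, $\tau_2=\operatorname{Im}\tau$, $u=\operatorname{Im}\zeta/\tau_2$ and $u_z=\operatorname{Im}z/\tau_2$. We allow smooth coefficients in $R$, and call $f$ the \emph{symbol} of the rank $r$ element $P^rf(\zeta-rz)$. Thus $x^{(r,k)}$ has symbol $Z^{3k}$. The product of symbols $f_1,f_2$ of ranks $r_1,r_2$ is
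\begin{equation}\label{eq:star}
f_1(\zeta-r_2z)\,f_2(\zeta+r_1z).
\end{equation}
The derivation $\partial=-2i\tau_2\,\partial_{\bar\zeta}$ commutes with $T$ and satisfies $\partial u=1$.

Let $N_r(v)=\sqrt{18r\tau_2}\,e^{-18\pi r\tau_2v^2}$. For $r\ge1$ and $k\in\frac13\bZ/3r\bZ$, let $\omega_{r,k}$ be the rank $r$ element with symbol
\begin{equation}\label{eq:omega}
\sum_{l\equiv k\ (3r)}q^{-l^2/2r}Z^{3l}\,N_r\Big(u-\frac l{3r}\Big)=N_r(u)\,\overline{\sum_{l\equiv k\ (3r)}q^{l^2/2r}Z^{-3l}} .
\end{equation}
These are a basis of the harmonic $(0,1)$-forms with values in our line bundle of degree $-9r$. On smooth $T$-invariant elements of rank $r$, the operator $\partial$ is injective, and the $\omega_{r,k}$ span a complement to its image. We call a series in the $\omega_{r,k}$ \emph{harmonic}.

\begin{theorem}\label{thm:mod}
There is a unique $g\in1+P\,C^\infty[[P]]$ such that $T(g)=gA$ and $\alpha=(\partial g)g^{-1}$ is harmonic. One has $\alpha=\sum_{r\ge1}\sum_{k\in\bZ/3r}\widehat h_{r,k}\,\omega_{r,k}$, where $\widehat h_{r,k}$ depends on $k$ modulo $r$. The difference $\widehat h_{r,k}-H_{r,k}$ is a polynomial in the $H_{r',k'}$ with $r'<r$, whose coefficients do not depend on the invariants. Moreover
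\[
\widehat h_{r,k}\Big(\frac z\tau,-\frac1\tau\Big)=\frac{i\,(-1)^{r-1}}{\sqrt{-i\tau r}}\ e^{-\pi i(3r^3+r)z^2/\tau}\sum_{l\bmod r}e^{-2\pi ikl/r}\ \widehat h_{r,l}(z,\tau).
\]
With $m=r_2k_1-r_1k_2$ and $n=rr_1r_2$, the holomorphic anomaly is
\[
(\partial_{\bar\tau}+u_z\partial_{\bar z})\,\widehat h_{r,k}=\frac{-i}{\sqrt{8\tau_2}}\sum_{\substack{r_1+r_2=r\\ k_1+k_2=k}}\frac{m+3nu_z}{\sqrt n}\,e^{-2\pi\tau_2(m+3nu_z)^2/n}\,q^{-m^2/2n}w^{-3m}\,\widehat h_{r_1,k_1}\widehat h_{r_2,k_2}.
\]
\end{theorem}

\begin{proof}
We construct $g$ for an arbitrary $A'\in1+P\,\CO[[P]]$, by induction on the rank. The equation $T(g)=gA'$ prescribes $T(g_r)-g_r$, and a partition of unity solves it. The solution is unique up to a $T$-invariant element. Exactly one choice makes $\alpha_r$ harmonic.

Equivalent series give the same $\alpha$. Conversely, every harmonic $\alpha$ arises in this way: solve $\partial g=\alpha g$ on $\bC^*$ rank by rank, and take $A'=g^{-1}T(g)$. Conjugation by $g$ identifies $\CA(A')$ with the smooth $T$-invariant solutions of
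\begin{equation}\label{eq:flat}
\partial X=[\alpha,X].
\end{equation}

For $A'=A$, the part of $g_r$ which is linear in the invariants has symbol
\[
\sum_{k\in\bZ}H_{r,k}\,q^{-k^2/2r}Z^{3k}\Big(\int_{-\infty}^{u-k/3r}N_r(v)\,dv-[k\le0]\Big).
\]
It contributes $\sum H_{r,k}\omega_{r,k}$ to $\alpha$. The other contributions are polynomial in the lower ranks. Since $A$ is invariant under $Z\mapsto e^{2\pi i/3}Z$, only integral $k$ occur. Tensoring with $\CO_{\bP^2}(-1)$ sends $\omega_{r,k}$ to $\omega_{r,k-r}$. It sends $A$ to the product over $(-4,-1]$, which is equivalent to $A$ through the product over $(-1,0]$. This gives the periodicity in $k$.

For the transformation law, define a map $\mathsf S$ from symbols at $(z/\tau,-1/\tau)$ to symbols at $(z,\tau)$. In rank $r$ it is
\[
(\mathsf Sf)(\zeta)=e^{\pi i(9r\zeta^2+3r^3z^2)/\tau}f(\zeta/\tau).
\]
It preserves $T$-invariant symbols and the product \eqref{eq:star}, and it satisfies $\partial\mathsf S=\tau\mathsf S\partial$. Poisson summation in \eqref{eq:omega} gives
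\[
\mathsf S\,\omega_{r,k}=\frac{e^{3\pi ir^3z^2/\tau}}{3\sqrt{-i\tau r}}\sum_{l\in\frac13\bZ/3r\bZ}e^{2\pi ikl/r}\,\omega_{r,l}.
\]
Let $\alpha'$ be the form at $(z/\tau,-1/\tau)$. Then $\tau\mathsf S\alpha'$ is harmonic. By Theorem \ref{thm:plane}, its equation \eqref{eq:flat} has solutions with arbitrary leading term in $B_1$. By Corollary \ref{cor:unique}, it is obtained from $\alpha$ by a substitution $P\mapsto\kappa P$. That is,
\[
\kappa^r\,\widehat h_{r,l}(z,\tau)=i\sqrt{-i\tau/r}\ e^{3\pi ir^3z^2/\tau}\sum_{k\bmod r}e^{2\pi ikl/r}\,\widehat h_{r,k}\Big(\frac z\tau,-\frac1\tau\Big).
\]
For $r=1$ we have $\widehat h_{1,0}=1/(\eta^3s(w))$, whose classical transformation law gives $\kappa=-e^{-\pi iz^2/\tau}$. Fourier inversion yields the stated formula.

For the anomaly, let $\nabla=\partial_{\bar\tau}+u\,\partial_{\bar\zeta}+u_z\partial_{\bar z}$. It annihilates $u$, $u_z$ and $A$. It is a derivation of \eqref{eq:star}, and it commutes with $T$ and $\partial$. The series $g$ depends smoothly on $(z,\tau)$, since its construction inverts a smooth family of injective elliptic operators. Hence $\phi=(\nabla g)g^{-1}$ is $T$-invariant, and
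\[
\nabla\alpha-\partial\phi=[\phi,\alpha].
\]
Let $\phi_0$ be obtained from $\alpha$ by replacing each $N_r(v)$ on the left of \eqref{eq:omega} by $\frac i{4\tau_2}vN_r(v)$. Since $\nabla N_r=\frac i{4\tau_2}(vN_r)'$, we have $\nabla\alpha-\partial\phi_0=\sum(\nabla\widehat h_{r,k})\,\omega_{r,k}$.

In a term of $[\phi_0,\alpha]$ the two Gaussians have arguments $v_1=u-r_2u_z-k_1/3r_1$ and $v_2=u+r_1u_z-k_2/3r_2$. They combine to
\[
(v_1-v_2)\,N_{r_1}(v_1)N_{r_2}(v_2)=-v_0\,N_{r_1r_2/r}(v_0)\,N_r\Big(u-\frac k{3r}\Big),\qquad v_0=\frac{m+3nu_z}{3r_1r_2}.
\]
So $[\phi_0,\alpha]$ is harmonic. If $\phi=\phi_0$ below rank $r$, then $\partial(\phi-\phi_0)$ is harmonic in rank $r$, and so $\phi=\phi_0$ in rank $r$ as well. Therefore $\sum(\nabla\widehat h_{r,k})\,\omega_{r,k}=[\phi_0,\alpha]$, which is the stated equation.
\end{proof}

The weight $-\frac12$ and the index $-\frac12(3r^3+r)$ are those predicted in \cite{AMP}.

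\end{document}
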